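# A subquadratic bound for Hurwitz's problem over the reals and the rationals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $(x_1^2+\dots+x_n^2)(y_1^2+\dots+y_n^2)$ is a sum of $O(n^{1.997})$ squares of bilinear forms with rational coefficients. The best previous bound over $\mathbb R$ was $O(n^2/\log n)$, from the Hurwitz–Radon construction of the 1920s. Hrubeš obtained a power saving in 2024 over $\mathbb C$ and in positive characteristic, by a method that does not apply over $\mathbb R$. We replace the Clifford algebra by a graded-commutative algebra whose commutation factor consists of Gauss sums. Transposition of suitable matrices then acts as a finite Fourier transform, and an elliptic quadric supplies the required cancellation.

## 1. Introduction

For a commutative ring $F$, let $\sigma_F(r,m)$ be the least $s$ for which there is an identity

$$
(x_1^2+\dots+x_r^2)(y_1^2+\dots+y_m^2)=z_1^2+\dots+z_s^2,
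$$

where each $z_k$ is a bilinear form in $x$ and $y$ with coefficients in $F$. Put $\sigma_F(n)=\sigma_F(n,n)$. Determining these numbers is Hurwitz's problem of 1898; see Shapiro's monograph [16]. In the classical case $F=\mathbb R$, it asks for the smallest target of a bilinear map $f:\mathbb R^r\times\mathbb R^m\to\mathbb R^s$ with $|f(x,y)|=|x|\,|y|$.

### Previous results

Trivially $\sigma_F(n)\le n^2$. The identities of Hurwitz [10] and Radon [14] give $\sigma_{\mathbb Z}(r,2^k)=2^k$ for some $r\ge 2k$. Splitting the variables into blocks yields

$$
\sigma_{\mathbb R}(n)\le\sigma_{\mathbb Q}(n)\le\sigma_{\mathbb Z}(n)=O(n^2/\log n).
$$

Many further families of identities are known, including those obtained from twisted group algebras over $(\mathbb Z_2)^k$ by Lenzhen, Morier-Genoud and Ovsienko [12]. To our knowledge, none improves this order of growth over $\mathbb R$.

Hrubeš [7] proved that $\sigma_F(n)=O(n^{1.62})$ for $F=\mathbb C$ and for all fields of positive characteristic. His construction uses Gram matrices that are not positive semidefinite, so it leaves the real case open. The distinction between the fields matters: Zhang and Zhu [17] recently showed that $\sigma_{\mathbb C}(12)\le18<\sigma_{\mathbb R}(12)$.

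The known lower bounds over $\mathbb R$ are linear in $n$ [16]. Hrubeš, Wigderson and Yehudayoff proved $\sigma_{\mathbb Z}(n)=\Omega(n^{6/5})$ [9]. They also related the growth of $\sigma_{\mathbb C}(n)$ to lower bounds for noncommutative circuits [8].

### New results

We show that a power saving is possible over $\mathbb R$, and even over $\mathbb Q$.

**Theorem 1.** *Let $c=\log(16/9)/\log(255\cdot2^{255})$, so that $c>0.003$. For every $n\ge1$,*

$$
\sigma_{\mathbb R}(n)\le 29\,n^{2-c}\qquad\text{and}\qquad \sigma_{\mathbb Q}(n)\le 7282\,n^{2-c}.
$$

Every field of characteristic zero contains $\mathbb Q$. Together with Hrubeš's theorem in positive characteristic, this gives $\sigma_F(n)=O(n^{1.997})$ for **every** field $F$.

For unbalanced formats, the saving is almost $r^{1/4}$.

**Theorem 2.** *For every $\varepsilon>0$ there is a constant $C$ such that*

$$
\sigma_{\mathbb R}(r,n)\le \sigma_{\mathbb Q}(r,n)\le C\,n\,r^{3/4+\varepsilon}
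\qquad\text{whenever } r\ge2 \text{ and } n\ge r^{C}.
$$

When $n$ is a fixed power of $r$, the Hurwitz–Radon construction gives only $O(nr/\log r)$.

### The method and its sources

Our starting point is the idea of Covolo, Ovsienko and Poncin [3], who build on [1, 13]. They regard a Clifford algebra as a commutative algebra up to a commutation factor. Homogeneous matrices of degree zero over it then behave like matrices with commuting entries.

We use this idea with a commutation factor, in the sense of Scheunert [15], that we are free to choose. Our degree-zero matrices inherit positivity from scalar matrices, while transposition multiplies their entries by the commutation factor (§3). If the factor consists of normalized Gauss sums, transposition becomes the Fourier transform of a finite field (§4). This property survives tensor products. A character sum over an elliptic quadric then turns it into a composition formula in which all coefficients are positive (§5).

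The Jordan–Wigner matrices [11] in §3 are classical. So is the character sum in §5, which expresses the two-weight property of the elliptic quadric [2]. Its use here was suggested by Goldberg and Shaked-Monderer [6], who used strongly regular graphs with similar spectra to find nearly opposite positive semidefinite and nonnegative matrices.

Apart from linear algebra and basic facts about finite and cyclotomic fields, the proof uses only Lagrange's four-square theorem and the absolute value of a Gauss sum.

## 2. Partial transposition

We regard a matrix on $\mathbb C^r\otimes\mathbb C^m$ as an $r\times r$ array of $m\times m$ blocks. Its *partial transpose* $Z^\Gamma$ is obtained by exchanging the blocks $(i,j)$ and $(j,i)$ for all $i,j$. Thus

$$
(E\otimes B)^\Gamma=E^{\mathsf T}\otimes B .
$$

We write $Z^*$ for the conjugate transpose.

Let $K\subset\mathbb C$ be a cyclotomic field. Call a matrix *$K$-positive* if its entries lie in $K$ and all its Galois conjugates, including itself, are Hermitian positive semidefinite.

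Automorphisms of $K$ commute with complex conjugation. Hence $T^*T$ is $K$-positive for every matrix $T$ over $K$. The class of $K$-positive matrices is closed under sums, positive rational multiples, tensor products, transposition, and simultaneous permutations of rows and columns.

The next lemma is an instance of the Gram matrix method [4].

**Lemma 3.** *Let $P,P'$ be $K$-positive matrices on $\mathbb C^r\otimes\mathbb C^m$ such that $P+(P')^\Gamma=\lambda I$ for a positive rational number $\lambda$. Put $\rho=\operatorname{rank}P+\operatorname{rank}P'$. Then*

$$
\sigma_{\mathbb R}(r,m)\le2\rho,\qquad \sigma_{\mathbb Q}(r,m)\le4[K:\mathbb Q]\,\rho .
$$

*Proof.* To a matrix $Z$ associate the polynomial $p_Z(x,y)=(x\otimes y)^{\mathsf T}Z\,(x\otimes y)$. We have

$$
p_{E\otimes B}=(x^{\mathsf T}Ex)(y^{\mathsf T}By)=p_{E^{\mathsf T}\otimes B},
$$

so $p_{Z^\Gamma}=p_Z$ for every $Z$. Consequently $Z=(P+P')/\lambda$ is a $K$-positive matrix of rank at most $\rho$ with

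$$
p_Z=p_I=\Big(\sum_i x_i^2\Big)\Big(\sum_j y_j^2\Big).
$$

This polynomial has rational coefficients. So every Galois conjugate of $Z$ is positive semidefinite, has rank at most $\rho$, and represents the same polynomial.

The matrix $(Z+\overline Z)/2$ is real and positive semidefinite, of rank at most $2\rho$. Its quadratic form is a sum of at most $2\rho$ squares of real linear forms. Evaluating at $x\otimes y$ proves the first bound.

The average of all Galois conjugates of $Z$ is rational and positive semidefinite, of rank at most $[K:\mathbb Q]\rho$. By diagonalization over $\mathbb Q$, its quadratic form is a positive rational combination of at most that many squares of rational linear forms. Every positive rational number is a sum of four rational squares. This proves the second bound. ∎

## 3. Hurwitz equations with an arbitrary commutation factor

The classical Hurwitz matrix equations are $A_i^{\mathsf T}A_i=I$ and $A_j^{\mathsf T}A_i=-A_i^{\mathsf T}A_j$ for $i\ne j$. We replace the sign by arbitrary phases.

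**Lemma 4.** *Let $\eta=(\eta_{ij})$ be a $t\times t$ matrix over $K$ with*

$$
|\eta_{ij}|=1,\qquad \eta_{ji}=\overline{\eta_{ij}},\qquad \eta_{ii}=1 .
$$

*There are $2^{t+1}\times2^t$ matrices $A_1,\dots,A_t$ over $K$ such that, for all $i,j$,*

$$
A_i^*A_i=I,\qquad A_j^*A_i=\eta_{ij}\,A_i^*A_j. \tag{1}
$$

*Proof.* Put

$$
S=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad D_{ij}=\begin{pmatrix}1&0\\0&\eta_{ij}\end{pmatrix},
$$

and define operators on $(\mathbb C^2)^{\otimes t}$ by

$$
a_i=D_{i1}\otimes\dots\otimes D_{i,i-1}\otimes S\otimes I\otimes\dots\otimes I .
$$

The $D_{ij}$ are unitary and $S^*S+SS^*=I$. Therefore

$$
a_i^*a_i+a_ia_i^*=I. \tag{2}
$$

Let $j<i$. The tensor factors of $a_i^*$ and $a_j$ commute in every position other than $j$. In position $j$ we have $D_{ij}^*S=\overline{\eta_{ij}}\,SD_{ij}^*$. Hence

$$
a_i^*a_j=\overline{\eta_{ij}}\;a_ja_i^*. \tag{3}
$$

Taking adjoints gives the same relation with $i$ and $j$ exchanged, so (3) holds for all $i\ne j$.

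Now set

$$
A_i=\begin{pmatrix}a_i\\ a_i^*\end{pmatrix}.
$$

Equation (2) says that $A_i^*A_i=I$. For $i\ne j$, equation (3) gives

$$
A_j^*A_i=a_j^*a_i+a_ja_i^*=\eta_{ij}\,(a_ia_j^*+a_i^*a_j)=\eta_{ij}\,A_i^*A_j .
$$

This proves (1). ∎

For a scalar $t\times t$ matrix $M$, define a block matrix on $\mathbb C^t\otimes\mathbb C^{2^t}$ by

$$
\Phi(M)=\big(M_{ij}\,A_i^*A_j\big)_{i,j}.
$$

The map $\Phi$ is linear. By (1),

$$
\Phi(I)=I,\qquad \Phi(M)^\Gamma=\Phi\big((\eta_{ij}M_{ji})_{i,j}\big). \tag{4}
$$

If $M_{ij}=\overline{b_i}\,b_j$ with all $b_i\in K$, then $\Phi(M)=T^*T$ for the block row $T=(b_1A_1\ \cdots\ b_tA_t)$. In that case

$$
\Phi(M)\text{ is $K$-positive and }\operatorname{rank}\Phi(M)\le2^{t+1}. \tag{5}
$$

*Remark.* The operator $a_i$ is left multiplication by $\xi_i$ in the $\mathbb Z^t$-graded-commutative algebra with relations $\xi_i\xi_j=\eta_{ij}\xi_j\xi_i$ and $\xi_i^2=0$, where $\deg\xi_i=e_i$. The matrix $\Phi(M)$ is the sum of $(M_{ij}a_i^*a_j)$ and $(M_{ij}a_ia_j^*)$. Their $(i,j)$ entries have degrees $e_j-e_i$ and $e_i-e_j$, respectively. These are the analogues of the degree-zero matrices of [3].

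## 4. Fourier systems

Let $V$ be a finite vector space over $\mathbb F_2$ with a nondegenerate symmetric bilinear form $\langle\ ,\ \rangle$.

**Definition.** A *Fourier system* over $K$ of format $(r,m)$, indexed by $V$, consists of two families $(U_v)_{v\in V}$ and $(U'_v)_{v\in V}$ of $K$-positive matrices on $\mathbb C^r\otimes\mathbb C^m$ such that

$$
U_0=U'_0=I \tag{F1}
$$

and

$$
(U'_v)^\Gamma=|V|^{-1/2}\sum_{w\in V}(-1)^{\langle v,w\rangle}U_w\qquad\text{for all }v\in V. \tag{F2}
$$

It has *cost at most $\gamma$* if both $\sum_v\operatorname{rank}U_v$ and $\sum_v\operatorname{rank}U'_v$ are at most $\gamma\, rm$.

The main point is that the cost can stay bounded while $|V|$ grows.

**Proposition 5.** *Let $q\ge4$ be a power of $4$, let $t=q-1$, and let $K=\mathbb Q(e^{2\pi\sqrt{-1}/t})$. There is a Fourier system over $K$ of format $(t,2^t)$ with $|V|=q$ and cost at most $3$.*

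*Proof.* Take $V=\mathbb F_q$ and $\langle v,w\rangle=\operatorname{Tr}(vw)$, where $\operatorname{Tr}$ is the trace to $\mathbb F_2$. Put $\psi(w)=(-1)^{\operatorname{Tr}w}$. For a nontrivial character $\theta$ of $\mathbb F_q^\times$, the Gauss sum

$$
G(\theta)=\sum_{w\ne0}\theta(w)\psi(w)
$$

satisfies $|G(\theta)|=\sqrt q$ [5, Chapter 5]. Since $\psi$ is real, $G(\overline\theta)=\overline{G(\theta)}$.

Let $\chi_1,\dots,\chi_t$ be all the characters of $\mathbb F_q^\times$. Define

$$
\eta_{ii}=1,\qquad \eta_{ij}=q^{-1/2}\,G(\overline{\chi_i}\chi_j)\quad(i\ne j).
$$

These numbers lie in $K$, because $\sqrt q$ is an integer, and they satisfy the hypotheses of Lemma 4. Let $\Phi$ be the resulting map.

Put $\kappa=\sqrt q+1$ and define $t\times t$ matrices by

$$
M_0=I,\qquad (M_w)_{ij}=\kappa^{-1}\,\overline{\chi_i(w)}\,\chi_j(w)\quad(w\ne0).
$$

Set $U_w=U'_w=\Phi(M_w)$. By (4) and (5), these matrices are $K$-positive and satisfy (F1). Moreover,

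$$
\sum_w\operatorname{rank}U_w\le t\,2^t+t\cdot2^{t+1}=3\,t\,2^t .
$$

By (4), condition (F2) follows from the scalar identities

$$
q^{-1/2}\sum_{w\in\mathbb F_q}\psi(vw)\,(M_w)_{ij}=\eta_{ij}\,(M_v)_{ji}. \tag{6}
$$

We check the four cases, writing $\theta=\overline{\chi_i}\chi_j$.

- If $i\ne j$ and $v\ne0$, the substitution $w\mapsto w/v$ shows that the left side is $\kappa^{-1}q^{-1/2}\,\overline{\theta(v)}\,G(\theta)$. This equals the right side.
- If $i\ne j$ and $v=0$, both sides vanish, since $\theta$ is nontrivial.
- If $i=j$ and $v\ne0$, the left side is $q^{-1/2}(1-\kappa^{-1})=\kappa^{-1}$, as required.
- If $i=j$ and $v=0$, the left side is $q^{-1/2}\big(1+(q-1)/\kappa\big)=1$, as required. ∎

**Lemma 6.** *Fourier systems over $K$ have the following closure properties.*

*(a) Systems indexed by $V_1$ and $V_2$, of formats $(r_1,m_1)$ and $(r_2,m_2)$ and costs at most $\gamma_1$ and $\gamma_2$, yield a system indexed by $V_1\oplus V_2$, of format $(r_1r_2,m_1m_2)$ and cost at most $\gamma_1\gamma_2$.*

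*(b) A system of format $(r,m)$ yields one of format $(m,r)$ with the same index space and the same cost.*

*Proof.* (a) Give $V_1\oplus V_2$ the orthogonal sum form. Take the matrices $U_{v_1}\otimes U_{v_2}$ and $U'_{v_1}\otimes U'_{v_2}$, and regroup the tensor factors as

$$
(\mathbb C^{r_1}\otimes\mathbb C^{r_2})\otimes(\mathbb C^{m_1}\otimes\mathbb C^{m_2}).
$$

Condition (F1) is clear. Both sides of (F2) factor as tensor products, and ranks multiply.

(b) Let $Z\mapsto Z^\flat$ be the linear map with $(E\otimes B)^\flat=B\otimes E$. It is a simultaneous permutation of rows and columns. We have

$$
\big((Z^{\mathsf T})^\flat\big)^\Gamma=(Z^\Gamma)^\flat,
$$

since for $Z=E\otimes B$ both sides equal $B\otimes E^{\mathsf T}$. Hence the families $U_v^\flat$ and $\big((U'_v)^{\mathsf T}\big)^\flat$ form the required system. ∎

## 5. From Fourier systems to composition formulas

Let $Q\ge2$ be a power of $2$. In this section $\operatorname{Tr}$ is the trace from $\mathbb F_Q$ to $\mathbb F_2$, and $\psi(a)=(-1)^{\operatorname{Tr}a}$. We write $[\mathcal E]$ for $1$ if the statement $\mathcal E$ holds and for $0$ otherwise.

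On the four-dimensional $\mathbb F_Q$-space $W=\mathbb F_Q\times\mathbb F_Q\times\mathbb F_{Q^2}$, consider the elliptic quadratic form

$$
f(a,b,z)=ab+z^{Q+1}.
$$

For $u=(a,b,z)$ and $u'=(a',b',z')$, its polar form is

$$
\beta(u,u')=f(u+u')+f(u)+f(u')=ab'+a'b+z\,(z')^Q+z^Qz' .
$$

This form is $\mathbb F_Q$-bilinear, symmetric and nondegenerate. Hence $\operatorname{Tr}\circ\beta$ is a nondegenerate symmetric $\mathbb F_2$-bilinear form. Let

$$
\Omega=\{u\in W: u\ne0,\ f(u)=0\}.
$$

**Lemma 7.** *For every $u\in W$,*

$$
\sum_{u'\in\Omega}\psi(\beta(u',u))=(Q-1)+Q^2(Q-1)\,[u=0]-Q^2\,[u\in\Omega]. \tag{7}
$$

*In particular, $|\Omega|=(Q-1)(Q^2+1)$.*

*Proof.* The norm $z\mapsto z^{Q+1}$ takes each value in $\mathbb F_Q^\times$ exactly $Q+1$ times. For $\lambda\in\mathbb F_Q^\times$ it follows that

$$
\sum_{u'\in W}\psi(\lambda f(u'))=\Big(\sum_{a,b}\psi(\lambda ab)\Big)\Big(\sum_z\psi(\lambda z^{Q+1})\Big)=Q\,\big(1-(Q+1)\big)=-Q^2 .
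$$

Since $\lambda f(u'+\lambda^{-1}u)=\lambda f(u')+\beta(u',u)+\lambda^{-1}f(u)$, we obtain

$$
\sum_{u'\in W}\psi\big(\lambda f(u')+\beta(u',u)\big)=-Q^2\,\psi(\lambda^{-1}f(u)).
$$

For $\lambda=0$ the sum on the left equals $Q^4[u=0]$. Averaging over all $\lambda\in\mathbb F_Q$ gives

$$
\sum_{u':\,f(u')=0}\psi(\beta(u',u))=Q^3[u=0]-Q\,\big(Q\,[f(u)=0]-1\big).
$$

Subtract the term $u'=0$ and use $[f(u)=0]=[u=0]+[u\in\Omega]$. This gives (7). The case $u=0$ gives $|\Omega|$. ∎

**Proposition 8.** *Suppose there is a Fourier system over $K$ of format $(r,m)$ and cost at most $\gamma$, with $|V|=Q^4$. Then*

$$
\sigma_{\mathbb R}(r,m)\le\frac{4\gamma}{Q}\,rm,\qquad \sigma_{\mathbb Q}(r,m)\le\frac{8[K:\mathbb Q]\,\gamma}{Q}\,rm .
$$

*Proof.* Let $g:W\to V$ be an $\mathbb F_2$-linear isomorphism. By nondegeneracy, there is a unique $\mathbb F_2$-linear isomorphism $g':W\to V$ with

$$
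\langle g'u',gu\rangle=\operatorname{Tr}\beta(u',u)\qquad(u,u'\in W).
$$

Both forms are symmetric, so $g\mapsto g'$ is an involution. Define the $K$-positive matrices

$$
P=\sum_{u\in\Omega}U_{gu},\qquad P'=\sum_{u'\in\Omega}U'_{g'u'} .
$$

By (F2) and (7),

$$
\begin{aligned}
(P')^\Gamma&=Q^{-2}\sum_{u\in W}\Big(\sum_{u'\in\Omega}\psi(\beta(u',u))\Big)U_{gu}\\
&=(Q-1)\,Q^{-2}\sum_{w\in V}U_w+(Q-1)\,U_0-P .
\end{aligned}
$$

Condition (F2) at $v=0$, together with (F1), gives $Q^{-2}\sum_wU_w=(U'_0)^\Gamma=I$. Also $U_0=I$. Thus, for every choice of $g$,

$$
P+(P')^\Gamma=2(Q-1)\,I. \tag{8}
$$

Now choose $g$ uniformly at random. Then $g'$ is also uniform. For each $u\ne0$, each of the vectors $gu$ and $g'u$ is uniformly distributed on $V\setminus\{0\}$. By subadditivity of rank,

$$
\mathbb E\big[\operatorname{rank}P+\operatorname{rank}P'\big]\le\frac{|\Omega|}{Q^4-1}\sum_{v\ne0}\big(\operatorname{rank}U_v+\operatorname{rank}U'_v\big)\le\frac{2\gamma\,rm}{Q+1}.
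$$

Fix a $g$ for which the sum of the two ranks is at most its expectation, and apply Lemma 3 to (8). ∎

## 6. Proofs of the theorems

The function $\sigma_F(r,m)$ is nondecreasing in each argument, because variables can be set to zero. It is subadditive in each argument, because the variables can be split into blocks.

### Proof of Theorem 1

Apply Proposition 5 with $q=256$. Then $t=255$ and $[K:\mathbb Q]=\varphi(255)=128$. Put $N=255\cdot2^{255}$.

For $k\ge1$, use Lemma 6 to tensor $k$ copies of this system with $k$ copies of the corresponding system of format $(2^t,t)$. The result has format $(N^k,N^k)$ and cost at most $9^k$. Its index space has size $256^{2k}=(16^k)^4$. Proposition 8 with $Q=16^k$ gives, for $F=\mathbb R$ and $F=\mathbb Q$,

$$
\sigma_F(N^k)\le C_F\Big(\frac9{16}\Big)^kN^{2k},\qquad C_{\mathbb R}=4,\quad C_{\mathbb Q}=1024. \tag{9}
$$

This also holds trivially for $k=0$.

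Given $n$, choose $k\ge0$ with $N^k\le n<N^{k+1}$. Split each of the two sets of variables into $\lceil n/N^k\rceil\le2n/N^k$ blocks of size at most $N^k$. Since $N^{-c}=9/16$, inequality (9) gives

$$
\sigma_F(n)\le4C_F\,n^2\Big(\frac9{16}\Big)^k=\frac{64}{9}\,C_F\,n^2\,N^{-c(k+1)}\le\frac{64}9\,C_F\,n^{2-c}.
$$

We have $64\cdot4/9<29$ and $64\cdot1024/9<7282$. Finally, $\log_2(16/9)>0.8$ and $\log_2N<263$, so $c>0.8/263>0.003$. ∎

### Proof of Theorem 2

We may assume $\varepsilon\le1/4$. Choose a power $q$ of $16$ such that $t=q-1$ satisfies $t^\varepsilon\ge3$. Then

$$
3\,t\,q^{-1/4}\le t^{3/4+\varepsilon}.
$$

Given $r\ge2$, let $\ell\ge1$ be the least integer with $t^\ell\ge r$, and put $m=2^{t\ell}$. Then $t^\ell<tr$. Also $\ell\le1+\log_2r\le2\log_2r$, so $m\le r^{2t}$.

The $\ell$-th tensor power of the system in Proposition 5 has format $(t^\ell,m)$ and cost at most $3^\ell$. Its index space has size $Q^4$, where $Q=q^{\ell/4}$ is a power of $2$. Since $[K:\mathbb Q]\le t$, Proposition 8 gives

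$$
\sigma_{\mathbb Q}(r,m)\le8t\,\big(3tq^{-1/4}\big)^\ell\,m\le8t\,(tr)^{3/4+\varepsilon}\,m\le8t^2\,r^{3/4+\varepsilon}\,m .
$$

If $n\ge r^{2t}$, split the $y$-variables into at most $2n/m$ blocks of size at most $m$. This gives

$$
\sigma_{\mathbb Q}(r,n)\le16t^2\,n\,r^{3/4+\varepsilon}.
$$

The theorem follows with $C=16t^2$. ∎

## 7. Remarks

The exponent in Theorem 1 has not been optimized, and the bound improves on the classical one only for very large $n$. The choice of $g$ in Proposition 8 is the only non-explicit step. It affects the number of squares, but the identity (8) holds for every $g$.

Our formulas have denominators, so the method does not decide whether $\sigma_{\mathbb Z}(n)=O(n^{2-\delta})$ for some $\delta>0$. The true order of growth of $\sigma_{\mathbb R}(n)$ also remains open.
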